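\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\X}{{\bf X}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newenvironment{proof}[2]{\par\noindent{\em Proof of #1 \ref{#2}.}}{\hfill$\square$\par\medskip}
\begin{document}
\title{Invariant measures and supercriticality conditions for asymmetric exclusion on the half-line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find all invariant measures of the finite-range asymmetric exclusion process on the
half-line with a reservoir, and give a necessary and sufficient condition for
convergence to each extremal one.
\end{abstract}

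\section{Introduction}\label{sec_intro}
This section describes the problem and the results informally. Precise statements are
in Section \ref{sec_results}. We consider the exclusion process on the positive
integers, with particles created and removed near the endpoint. We ask what its
invariant measures are, and which initial states converge to a given one.

On $\Z$, the first question is treated in \cite{lig76} for nearest-neighbour jumps and
in \cite{blm} for general kernels. For the second, \cite{bam} gives a sufficient
condition in terms of asymptotic densities. It is pointed out in \cite{bmrs1} that a
necessary and sufficient condition seems hard to obtain for exclusion.

On the half-line, the closest earlier result is due to Liggett \cite{lig75}; see
\cite{lig77} for related results with longer jumps. He considered nearest-neighbour
jumps with a drift away from a reservoir of density $\lambda$, and a product initial
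measure whose marginals tend to $\sigma$ at infinity. He proved that the process
converges, and that the limit depends on $\sigma$ only through
$\max(\sigma,1/2,1-\lambda)$. Such limits have since been described explicitly
\cite{sw,yang}, and multi-species invariant measures are constructed in \cite{bt}.
This leaves open whether there are other extremal invariant measures. The same question
for the half-line KPZ equation is the subject of a conjecture of Barraquand and Corwin
\cite{bc}, which we do not address. It was recently answered by Das, Sorensen and Yang
\cite{dsy} for half-space geometric last-passage percolation, an exactly solvable
model. To our knowledge it has remained open for exclusion, even with nearest-neighbour
jumps.

We answer both questions for all irreducible finite-range kernels with nonzero drift,
and for general creation and removal rates. No exact solvability is used. It is
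convenient to exchange particles and holes, so that the drift points towards the
reservoir. There is then a critical density $\rho_c\in(0,1/2]$, and the extremal
invariant measures form a family $(\mu_\rho)_{0\le\rho\le\rho_c}$. The process started
from a configuration $\eta_0$ converges to the maximal measure $\mu_{\rho_c}$ if and
only if
\begin{equation}\label{super}
\liminf_{n\to\infty}\frac1n\sum_{x=1}^n\eta_0(x)\ge\rho_c .
\end{equation}
It converges to $\mu_\rho$, for $\rho<\rho_c$, if and only if these averages tend to
$\rho$. In all other cases it does not converge.

The method comes from the work of Bahadoran, Mountford, Ravishankar and Saada
\cite{bmrs1,bmrs2} on the zero-range process with site disorder, where slow sites limit
the current. They compare the process with a \emph{source process}, which starts empty
on one side of a distant point and saturated on the other. Comparing currents gives,
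through a Legendre transform, the necessity of a condition like \eqref{super}. A local
ordering between the two processes gives its sufficiency. Here the reservoir plays the
part of the slow sites. We use the source both as an upper and as a lower bound, and in
this way reach every equilibrium.

The ordering in \cite{bmrs1,bmrs2} requires nearest-neighbour jumps, and their criterion
fails for longer ones \cite[Theorem 2.3]{bmrs1}. We replace it with the fact that a
discrepancy between two coupled exclusion processes is unlikely to survive many meetings
with discrepancies of the other sign. That idea goes back to \cite{brm} and is also used
in \cite{bam}. Apart from textbook facts, the only result we assume is the hydrodynamic
limit on $\Z$.

\section{Notation and results}\label{sec_results}
We write $\N=\{0,1,\ldots\}$ and $\N^*=\N\setminus\{0\}$. The state space
$\X:=\{0,1\}^{\N^*}$ has the product topology and the coordinatewise order. The empty
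and full configurations are ${\bf 0}$ and ${\bf 1}$, and $\nu_\lambda$ is the Bernoulli
product measure of density $\lambda$. For $n\in\N$, let
$S_n(\eta):=\sum_{x=1}^n\eta(x)$.

Fix $R\in\N^*$ and a probability measure $p$ on $\{-R,\ldots,R\}\setminus\{0\}$. We
assume that
\begin{equation}\label{hyp_p}
m:=-\sum_z zp(z)>0,\qquad -1\mbox{ is a sum of points of the support of }p .
\end{equation}
Repetitions are allowed in the sum. When $m>0$, the second condition is equivalent to
the usual irreducibility assumption $\sum_n[p^{*n}(z)+p^{*n}(-z)]>0$ for all $z\in\Z$.
Let $\alpha,\gamma:\N^*\to[0,\infty)$ satisfy
\begin{equation}\label{hyp_bd}
\alpha(x)=\gamma(x)=0\mbox{ for }x>R,\qquad\gamma(1)>0 .
\end{equation}
Assumptions \eqref{hyp_p}--\eqref{hyp_bd} hold throughout. The process $(\eta_t)$ has
generator
\begin{align*}
LF(\eta)={}&\sum_{x,y\ge1}p(y-x)\eta(x)(1-\eta(y))\,[F(\eta^{x,y})-F(\eta)]\\
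&+\sum_{x\ge1}\big[\alpha(x)(1-\eta(x))+\gamma(x)\eta(x)\big]\,[F(\eta^x)-F(\eta)],
\end{align*}
where $\eta^{x,y}$ exchanges the values at $x$ and $y$, and $\eta^x$ flips the value at
$x$. The process is Feller and attractive \cite{lig85}. Started from ${\bf 1}$, its law
decreases to the maximal invariant measure $\mu_c$. The net rate at which particles
leave the system is the increasing function
\[
j(\eta):=\sum_{x}\big[\gamma(x)\eta(x)-\alpha(x)(1-\eta(x))\big].
\]
Set $J_c:=\int j\,d\mu_c$ and $f(u):=mu(1-u)$. We shall see that $0<J_c\le m/4$. The
\emph{critical density} is the solution of
\[
f(\rho_c)=J_c,\qquad\rho_c\in(0,1/2].
\]
For $\rho\in[0,\rho_c]$, a probability measure $\mu$ on $\X$ satisfies condition
$(C_\rho)$ if, for every $\varepsilon>0$,
\[
\begin{array}{ll}
\lim_{n\to\infty}\mu\big(|S_n/n-\rho|>\varepsilon\big)=0&\quad\mbox{when }\rho<\rho_c,\\[1mm]
\lim_{n\to\infty}\mu\big(S_n/n<\rho_c-\varepsilon\big)=0&\quad\mbox{when }\rho=\rho_c .
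\end{array}
\]
A random or deterministic configuration satisfies $(C_\rho)$ if its law does. For a
deterministic one this means $S_n/n\to\rho$ in the first case, and \eqref{super} in the
second. We also set
\[
\varrho(\eta):=\min\Big(\rho_c,\ \liminf_{n\to\infty}S_n(\eta)/n\Big).
\]

The first result, proved in Section \ref{sec_coupling}, concerns the basic coupling of
Subsection \ref{sub_harris}. It is an analogue, in probability, of the one force--one
solution principle of \cite{dsy}.
\begin{theorem}\label{th_coupling}
If $\eta_0$ and $\eta_0'$ satisfy $(C_\rho)$ for the same $\rho\in[0,\rho_c]$, then
$\lim_{t\to\infty}\Prob(\eta_t(x)\ne\eta_t'(x))=0$ for every $x\in\N^*$.
\end{theorem}
From it we deduce the classification of invariant measures in Section \ref{sec_inv}.
\begin{theorem}\label{th_inv}
For each $\rho\in[0,\rho_c]$, exactly one invariant measure $\mu_\rho$ satisfies
$(C_\rho)$. It has current $\int j\,d\mu_\rho=f(\rho)$, and $\mu_{\rho_c}=\mu_c$. The
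family $(\mu_\rho)$ is stochastically increasing and weakly continuous. It is the set of
all extremal invariant measures, and every invariant measure $\mu$ satisfies
$\mu=\int\mu_{\varrho(\eta)}\,\mu(d\eta)$.
\end{theorem}
The domains of attraction are identified in Section \ref{sec_conv}.
\begin{theorem}\label{th_conv}
Let $\rho\in[0,\rho_c]$, and let $\eta_0$ have any law. The following are equivalent:

(i) $\eta_0$ satisfies $(C_\rho)$;

(ii) $\eta_t$ converges in distribution to $\mu_\rho$ as $t\to\infty$;

(iii) $t^{-1}\int_0^t\Prob(\eta_s\in\cdot)\,ds$ converges weakly to $\mu_\rho$ as
$t\to\infty$.

\noindent If $\eta_0$ is deterministic and satisfies none of the conditions $(C_\rho)$,
then neither the law of $\eta_t$ nor its time average has a limit.
\end{theorem}
The critical density is explicit for the two classical kinds of reservoir. Let
\[
a(x):=\sum_{y\le0}p(x-y),\qquad b(x):=\sum_{y\le0}p(y-x),\qquad x\in\N^*.
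\]
\begin{proposition}\label{prop_explicit}
We have $\rho_c=\min(1/2,1-\lambda)$ in each of the following cases.

(a) $\alpha=\lambda a$ and $\gamma=(1-\lambda)b$ for some $\lambda\in[0,1)$.

(b) $R=1$, and $\lambda$ is the largest root in $[0,1)$ of
$\gamma(1)\lambda-\alpha(1)(1-\lambda)=f(\lambda)$.
\end{proposition}
This is proved in Section \ref{sec_explicit}. Exchanging particles and holes reverses
the kernel and swaps $\alpha$ and $\gamma$, so our results also cover a drift away from
the reservoir. In that convention, for a reservoir of density $\lambda>0$, the extremal
invariant measures are indexed by $\sigma\in[\sigma_c,1]$, where
$\sigma_c=\max(1/2,1-\lambda)$. A configuration is attracted to the minimal one if and
only if $\limsup S_n/n\le\sigma_c$, and to the one with index $\sigma>\sigma_c$ if and
only if $S_n/n\to\sigma$. In particular, the limits found in \cite{lig75} are the only
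extremal invariant measures of that model.

\section{Preliminaries}\label{sec_prel}
\subsection{Harris construction}\label{sub_harris}
We use independent Poisson processes of marks. There are \emph{jump marks} $(x,y)$ at
rate $p(y-x)$ for $x,y\in\Z$. There are also \emph{boundary marks} at each $x\in[1,R]$:
creation marks at rate $\alpha(x)$ and removal marks at rate $\gamma(x)$. At a jump mark
$(x,y)$, a particle at $x$ moves to $y$ if $y$ is vacant. A creation mark sets the value
at its site to $1$, and a removal mark sets it to $0$.

The process on $\N^*$ ignores jump marks with an endpoint outside $\N^*$. The process on
$\Z$ uses all jump marks and no boundary marks. All processes are built from the same
marks, and random initial configurations are independent of the marks. This is the basic
coupling, and it preserves the order. Adding creation marks or deleting removal marks
can only raise the process.

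For $\lambda\in(0,1)$ and a cylinder function $F$, a change of variables gives
\[
\int LF\,d\nu_\lambda=\sum_{x=1}^R\Big[\frac{\alpha(x)(1-\lambda)-\gamma(x)\lambda}{\lambda(1-\lambda)}
+b(x)-a(x)\Big]\int F(\eta)(\eta(x)-\lambda)\,\nu_\lambda(d\eta).
\]
Hence $\nu_\lambda$ is invariant when
\begin{equation}\label{product}
\gamma(x)\lambda-\alpha(x)(1-\lambda)=\lambda(1-\lambda)[b(x)-a(x)]\quad\mbox{for all }x .
\end{equation}
In that case $\int j\,d\nu_\lambda=f(\lambda)$, because $\sum_x[b(x)-a(x)]=m$. Condition
\eqref{product} holds in both cases of Proposition \ref{prop_explicit}.

\subsection{Finite propagation}
Set $V:=2R^2$, so that $V>m$.
\begin{lemma}\label{lem_prop}
Consider two processes, each on $\N^*$ or $\Z$, that agree initially on $(k,\infty)$,
where $k\ge R$. With probability tending to $1$ as $t\to\infty$, uniformly in $k$ and in
the initial configurations, they agree on $(k+Vt,\infty)$ throughout $[0,t]$. On $\Z$,
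$k$ may be arbitrary and the reflected statement also holds.
\end{lemma}
\begin{proof}{Lemma}{lem_prop}
Start a front at $k+1/2$, and move it $R$ steps to the right whenever a jump mark has
one endpoint on each side of it. The processes agree to the right of the front. The
front moves at the times of a Poisson process of rate $\sum_z|z|p(z)\le R$.
\end{proof}

\subsection{Currents}
Let $\Gamma_t(\eta)$ be the number of particles removed minus the number created up to
time $t$, for the process started from $\eta$. Then
\begin{equation}\label{mean_current}
\Exp\Gamma_t(\eta)=\int_0^t\Exp j(\eta_s)\,ds ,
\end{equation}
and $|\Gamma_t-\Gamma_s|$ is at most the number of boundary marks in $(s,t]$. At a
boundary mark at $x$, $\Gamma$ changes by $\eta_{t-}(x)$ or by $\eta_{t-}(x)-1$. So
$\Gamma_t(\eta)$ is nondecreasing in $\eta$.

Note that $\Gamma_t({\bf 1})$ is the number of holes at time $t$. By
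\eqref{mean_current}, its mean is $J_ct+o(t)$. Therefore
\begin{equation}\label{mono_rates}
J_c\mbox{ is nonincreasing in }\alpha\mbox{ and nondecreasing in }\gamma .
\end{equation}
\begin{lemma}\label{lem_full}
We have $\Gamma_t({\bf 1})/t\to J_c$ in probability, and $J_c>0$.
\end{lemma}
\begin{proof}{Lemma}{lem_full}
Refilling all sites at a given time can only increase the later current. So
$\Gamma_t({\bf 1})$ is subadditive, and Kingman's theorem gives the limit.

For positivity, \eqref{mono_rates} allows us to assume that $\alpha\ge a$ and
$\gamma=\kappa b(1){\bf 1}_{\{1\}}$, with $\kappa>0$ small. The process started from
${\bf 1}$ then dominates the stationary process with rates $((1-\kappa)a,\kappa b)$ and
law $\nu_{1-\kappa}$. Thus $\chi_t:=1-\eta_t$ satisfies $\Exp\chi_t(x)\le\kappa$ and
$\Exp[\chi_t(x)\chi_t(y)]\le\kappa^2$ for $x\ne y$.

Consider a single walk on $\N^*$ that jumps from $x$ to $y$ at rate $p(x-y)$ and is
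killed at rate $\alpha(x)$. Let $q(x)$ be its probability of surviving forever from $x$.
Its drift is $m>0$, so $q(1)>0$ and $1-q$ decays exponentially. Moreover
$\sum_{y\ge1}p(x-y)[q(y)-q(x)]=\alpha(x)q(x)$. Hence
\begin{align*}
\frac{d}{dt}\Exp\sum_xq(x)\chi_t(x)={}&\kappa b(1)q(1)\big(1-\Exp\chi_t(1)\big)\\
&-\sum_{x,y\ge1}p(x-y)[q(y)-q(x)]\,\Exp[\chi_t(x)\chi_t(y)] .
\end{align*}
The right side is at least $\kappa(1-\kappa)b(1)q(1)-C\kappa^2$, with $C$ independent of
$\kappa$. This is positive for small $\kappa$, and
$\Gamma_t({\bf 1})\ge\sum_xq(x)\chi_t(x)$.
\end{proof}

\subsection{Hydrodynamic limits}
For $r\in[0,1]$, $t\ge0$ and real $y$, define the Legendre transform
\[
G_r(t,y):=\max_{0\le u\le r}\,[tf(u)-yu].
\]
It is convex and positively homogeneous in $(t,y)$, hence subadditive. It is
nonincreasing and $1$-Lipschitz in $y$. We have $G_r(t,y)=0$ for $y\ge mt$, and
$G_1(t,y)=-y$ for $y\le-mt$. If $u\in[0,r]$ and $y=tf'(u)$, the maximum is attained
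at $u$.

We use the following theorem of \cite{bgrs1,bgrs2}, which extends \cite{rez} to
arbitrary initial configurations.
\begin{theorem}\label{th_hydro}
Assume \eqref{hyp_p}. Let $\zeta^N_0\in\{0,1\}^\Z$ be such that
$N^{-1}\sum_x\zeta_0^N(x)\delta_{x/N}$ converges vaguely to $u_0(x)dx$. Then for each
$t>0$, the process on $\Z$ satisfies
$N^{-1}\sum_x\zeta^N_{Nt}(x)\delta_{x/N}\to u(t,x)dx$ vaguely in probability, where $u$
is the entropy solution of $\partial_tu=\partial_xf(u)$ with initial datum $u_0$.
\end{theorem}
For $\zeta\in\{0,1\}^\Z$, define $F_\zeta$ by $F_\zeta(0)=0$ and
$F_\zeta(y)-F_\zeta(y-1)=\zeta(y)$. Let $Q_t(\zeta)$ be the net number of jumps from
$(0,\infty)$ to $(-\infty,0]$ up to time $t$, for the process on $\Z$ started from
$\zeta$.
\begin{corollary}\label{cor_line}
As $t\to\infty$, uniformly in $\zeta$,
\[
t^{-1}\Big(Q_t(\zeta)-\min_{y\in\Z}\,[F_\zeta(y)+G_1(t,y)]\Big)\to0\quad\mbox{in probability.}
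\]
The minimum is attained at some $|y|\le mt+1$.
\end{corollary}
\begin{proof}{Corollary}{cor_line}
The last claim follows from the form of $G_1(t,y)$ for $|y|\ge mt$. For the first, it is
enough to treat integer times $N\to\infty$ and an arbitrary sequence $\zeta^N$, along a
subsequence. By Lemma \ref{lem_prop}, we may empty all sites outside $[-2VN,2VN]$. Choose
the subsequence so that $N^{-1}F_{\zeta^N}(\lfloor Ny\rfloor)$ converges uniformly to a
function $h_0(y)$.

By the Hopf--Lax formula \cite[Chapter 3]{evans}, the entropy solution with datum $h_0'$
is $\partial_xh$, where $h(t,x)=\min_y[h_0(y)+G_1(t,y-x)]$. Now $Q_N$ is the decrease in
the number of particles to the right of $0$. With probability tending to $1$, these
particles stay in $[1,4VN]$. So Theorem \ref{th_hydro} gives
$Q_N/N\to\int_0^\infty[h_0'(x)-\partial_xh(1,x)]\,dx=h(1,0)$.
\end{proof}

We now compute the current into the reservoir. Write $G:=G_{\rho_c}$ and
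\[
\Phi_t(\eta):=\min_{n\in\N}\,[S_n(\eta)+G(t,n)] .
\]
Then $0\le\Phi_t\le J_ct$, and the minimum is attained at some $n\le mt+1$. The formula
below is the one expected for a flux-limited boundary condition \cite{im}. Hydrodynamic
limits with reservoirs of type (a) in Proposition \ref{prop_explicit} are proved in
\cite{bah}. We give a direct proof for general rates.
\begin{proposition}\label{prop_current}
We have $J_c\le m/4$, so that $\rho_c$ is well defined, and
\[
\lim_{t\to\infty}\ \sup_{\eta\in\X}\ t^{-1}\Exp\big|\Gamma_t(\eta)-\Phi_t(\eta)\big|=0 .
\]
\end{proposition}
\begin{proof}{Proposition}{prop_current}
For real $x\ge0$, let $H_t(x):=\Gamma_t+S_{\lfloor x\rfloor}(\eta_t)$. If $x\ge R$, then
$H_t(x)-H_s(x)$ is the net number of jumps from $(x,\infty)$ to $[1,x]$ during $(s,t]$.

Take any sequence of real numbers $N\to\infty$ and initial configurations $\eta^N$. Set
$h^N(t,x):=N^{-1}H_{Nt}(Nx)$, and define $\bar h^N$ in the same way from the initial
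configuration ${\bf 1}$. Increments of $H$ in time are bounded by Poisson counts of
bounded rate. So along a subsequence, $(h^N,\bar h^N)$ converges in law, locally
uniformly, to a pair $(h,\bar h)$ of Lipschitz functions. Both are nondecreasing and
$1$-Lipschitz in $x$, and $h_0:=h(0,\cdot)$ is deterministic. Put $\varphi(t):=h(t,0)$.
Since $\Gamma_N/N$ is uniformly integrable, it suffices to prove that $J_c\le m/4$ and
that almost surely
\begin{equation}\label{goal}
\varphi(1)=\min_{y\ge0}\,[h_0(y)+G(1,y)].
\end{equation}

\emph{Step 1: the bulk.} At time $Ns$, extend the configuration to $\Z$ by empty sites.
The Markov property, Lemma \ref{lem_prop} and Corollary \ref{cor_line} give
\begin{equation}\label{local_hl}
h(t,x)=\min_{y\ge0}\,[h(s,y)+G_1(t-s,y-x)]\qquad\mbox{if }x>V(t-s)>0,
\end{equation}
with a minimizer such that $|y-x|\le m(t-s)$. By continuity, this holds almost surely
for all such $s,t,x$ at once. We draw two consequences. First,
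\begin{equation}\label{sub}
h(t,x)\le h(s,y)+G_1(t-s,y-x)\qquad\mbox{for all }s<t\mbox{ and }x,y\ge0 .
\end{equation}
For $x,y>0$, cut the segment from $(s,y)$ to $(t,x)$ into short pieces and apply
\eqref{local_hl} to each. The other cases follow by continuity. Second, for $t,x>0$
there are $s\in[0,t)$ and $y\ge0$ such that
\begin{equation}\label{sup}
h(t,x)\ge h(s,y)+G_1(t-s,y-x),\qquad s=0\mbox{ or }y=0 .
\end{equation}
Indeed, follow minimizers of \eqref{local_hl} backwards with time step $t/k$, until the
time is $0$ or the position is at most $Vt/k$. Add the resulting equalities, use the
subadditivity of $G_1$, and let $k\to\infty$ along a subsequence. All of this also
applies to $\bar h$.

\emph{Step 2: comparison with the full configuration.} By Lemma \ref{lem_full} and
monotonicity,
\begin{equation}\label{cap}
\bar h(t,0)=J_ct,\qquad\varphi(t)-\varphi(s)\le J_c(t-s)\quad\mbox{for }s<t .
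\end{equation}
Then \eqref{sub} for $\bar h$ gives $J_c\le G_1(1,0)=m/4$.

Let $t>0$ and $u\in(1-\rho_c,1]$, so that $f(u)<J_c$ and $f'(u)<0$. For small $x>0$ we
have $\tau:=x/|f'(u)|<t$, and $G_1(\tau,-x)=\tau f(u)+ux$. Attractiveness and
\eqref{sub} for $\bar h$ give
\begin{equation}\label{slope}
h(t,x)-\varphi(t)\le\bar h(t,x)-\bar h(t,0)\le G_1(\tau,-x)-J_c\tau<ux .
\end{equation}

\emph{Step 3: the boundary.} Let $\psi(t):=\min_{y\ge0}[h_0(y)+G_1(t,y)]$. By
\eqref{sub}, $\varphi\le\psi$. We claim that $\varphi'(t)=J_c$ at every $t>0$ where
$\varphi$ is differentiable and $\varphi(t)<\psi(t)$.

If not, then $\varphi'(t)<J_c$ by \eqref{cap}. Choose $u\in(1-\rho_c,1]$ with
$f(u)>\varphi'(t)$. Then choose $\delta\in(0,t)$ such that
$\varphi(t)-\varphi(s)\le f(u)(t-s)$ for $s\in[t-\delta,t]$. Let $x>0$ be small, and take
$(s,y)$ as in \eqref{sup}. If $s=0$, then $h(t,x)\ge\psi(t)$, which is impossible for
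small $x$ because $h(t,x)\le\varphi(t)+x$. So $y=0$. If $s\ge t-\delta$, then
\[
h(t,x)\ge\varphi(s)+(t-s)f(u)+ux\ge\varphi(t)+ux ,
\]
which contradicts \eqref{slope}. If $s<t-\delta$, then $G_1(t-s,-x)\ge J_c(t-s)$ and
\eqref{cap} give
\[
h(t,x)\ge\varphi(s)+J_c(t-s)\ge\varphi(t-\delta)+J_c\delta\ge\varphi(t)+\delta[J_c-f(u)] ,
\]
which is again impossible for small $x$. This proves the claim.

\emph{Step 4: conclusion.} We have
\[
\varphi(1)=\min_{0\le s\le1}\,[\psi(s)+J_c(1-s)] .
\]
The inequality $\le$ follows from \eqref{cap} and $\varphi\le\psi$. By Step 3, equality
holds at the last $s\le1$ with $\varphi(s)=\psi(s)$, which exists since
$\varphi(0)=\psi(0)=0$. To obtain \eqref{goal}, it remains to check that for $y\ge0$,
\[
\min_{0\le s\le1}\,[G_1(s,y)+J_c(1-s)]=G(1,y).
\]
The inequality $\ge$ holds because $f\le J_c$ on $[0,\rho_c]$. Equality is attained at
$s=1$ if $y\ge f'(\rho_c)$, and at $s=y/f'(\rho_c)$ otherwise.
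\end{proof}

Inverting the Legendre transform shows that the current determines the density.
\begin{lemma}\label{lem_legendre}
Let $\rho\in[0,\rho_c]$. A possibly random $\eta_0$ satisfies $(C_\rho)$ if and only if
$\Phi_t(\eta_0)/t\to f(\rho)$ in probability. This in turn is equivalent to
$\Gamma_t(\eta_0)/t\to f(\rho)$ in $L^1$.
\end{lemma}
\begin{proof}{Lemma}{lem_legendre}
The second equivalence follows from Proposition \ref{prop_current}. For the first,
consider the subsequential limits in law $h_0$ of
$y\mapsto t^{-1}S_{\lfloor ty\rfloor}(\eta_0)$ as $t\to\infty$. They are nondecreasing
and $1$-Lipschitz, with $h_0(0)=0$. The convergence of $\Phi_t/t$ to $f(\rho)$ means
that every such limit almost surely satisfies
\begin{equation}\label{leg1}
\min_{y\ge0}\,[h_0(y)+G(s,y)]=sf(\rho)\quad\mbox{for all }s>0 .
\end{equation}
Condition $(C_\rho)$ means that every such limit almost surely satisfies
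\begin{equation}\label{leg2}
h_0(y)\ge\rho y\mbox{ for all }y\ge0,\quad\mbox{with equality if }\rho<\rho_c .
\end{equation}
We show that \eqref{leg1} and \eqref{leg2} are equivalent.

Assume \eqref{leg2}. Since $G(s,y)\ge sf(\rho)-\rho y$, the minimum in \eqref{leg1} is at
least $sf(\rho)$. This value is attained at $y=0$ if $\rho=\rho_c$, and at $y=sf'(\rho)$
otherwise.

Assume \eqref{leg1}. For $y>0$ and $0\le u<\rho$, take $s=y/f'(u)$. Then
$h_0(y)\ge s[f(\rho)-f(u)]+uy\ge uy$. Hence $h_0(y)\ge\rho y$. Now let $\rho<\rho_c$, and
let $y$ be a minimizer in \eqref{leg1}. Then
\[
sf(\rho)=h_0(y)+G(s,y)\ge\rho y+G(s,y)\ge sf(\rho).
\]
So $h_0(y)=\rho y$, and $\rho$ is a maximizer in $G(s,y)$. The latter forces
$y=sf'(\rho)$ if $\rho>0$, and $y\ge sm$ if $\rho=0$. Since $s$ is arbitrary and $h_0$ is
nondecreasing, \eqref{leg2} follows.
\end{proof}

\subsection{Discrepancies}
Let $(\eta_t,\xi_t)$ be two coupled processes on $\N^*$. A site is \emph{full} or
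\emph{empty} if its pair of values is $(1,1)$ or $(0,0)$. It carries a \emph{positive}
or \emph{negative discrepancy} if the pair is $(1,0)$ or $(0,1)$. Give rank $2$ to full
sites, rank $1$ to discrepancies and rank $0$ to empty sites. We label the discrepancies
at time $0$. A jump mark $(x,y)$ acts as follows.
\begin{itemize}
\item If $x$ has higher rank than $y$, their contents are exchanged.
\item If they carry discrepancies of opposite signs, both are \emph{annihilated}.
\item If they carry discrepancies of the same sign, we agree to exchange the labels.
\end{itemize}
Otherwise nothing happens. A boundary mark \emph{kills} the discrepancy at its site, if
there is one. No discrepancy is ever created. If $A^\pm_t$ are the numbers of positive
and negative discrepancies killed by time $t$, then
\begin{equation}\label{kills}
\Gamma_t(\eta_0)-\Gamma_t(\xi_0)=A_t^+-A_t^- .
\end{equation}

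By \eqref{hyp_p}, for $1\le y<x$ there is a self-avoiding \emph{path} from $x$ to $y$ in
$\N^*$, with steps in the support of $p$ and length bounded in terms of $x-y$. To see
this, go from $x$ to $x-1$ by making the positive steps first, repeat, and erase loops.

\begin{lemma}\label{lem_kill}
For each $K$ there is $C_K<\infty$ such that, for all coupled processes and all $t$,
\[
\Prob(\eta_t\ne\xi_t\mbox{ on }[1,K])\le C_K\int_t^{t+1}\sum_x[\alpha(x)+\gamma(x)]\,
\Exp|\eta_s(x)-\xi_s(x)|\,ds .
\]
\end{lemma}
\begin{proof}{Lemma}{lem_kill}
The integral is the mean number of kills in $(t,t+1]$. Suppose some $x\le K$ carries a
discrepancy at time $t$. Take a path from $x$ to $1$, and consider the last discrepancy
on it. The contents of the full sites ahead of it can be moved to $1$ and removed, one
at a time, since $\gamma(1)>0$. The discrepancy can then be moved to $1$ and killed.
This takes a number of marks bounded in terms of $K$. With probability bounded below in
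terms of $K$, they are exactly the marks touching the path during $(t,t+1]$, in the
right order.
\end{proof}

We say that two labels \emph{meet} if, at some time, both are alive and at distance at
most $R$. Labels of opposite signs must meet before they can change order.
\begin{lemma}\label{lem_meet}
There are $C,c>0$, independent of the initial configurations, such that a given label
ever meets more than $k$ labels of the opposite sign with probability at most $Ce^{-ck}$.
\end{lemma}
\begin{proof}{Lemma}{lem_meet}
Suppose label $i$ is within distance $R$ of an opposite label. Take a path from the
larger of their two sites to the smaller. Shorten it so that one endpoint carries $i$,
the other carries an opposite label, and no other site on it carries an opposite label.

Using only marks along the path that exchange contents of different ranks, we can sort
the path so that ranks are nondecreasing along it. This does not change the order of the
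discrepancies on the path, and it makes them consecutive. Label exchanges then bring $i$
next to the opposite label, and one more mark annihilates the two. So there is a word of
at most $\ell$ jump marks that annihilates $i$. All its marks lie within distance $r$ of
$i$, and $\ell,r$ depend only on $p$ and $R$.

Start an \emph{attempt} at the first time when $i$ is within distance $R$ of an opposite
label. Let $W$ be the set of sites within distance $r+(\ell+1)R$ of $i$ at that time.
The attempt ends at the $\ell$-th subsequent mark touching $W$. The total rate of such
marks is bounded. So, given the past, they begin with the above word with probability at
least some constant $\theta>0$, and then $i$ is annihilated. The next attempt starts as
soon as the previous one has ended and $i$ is again within distance $R$ of an opposite
label. By the strong Markov property, there are more than $k$ attempts with probability
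at most $(1-\theta)^k$.

Between attempts, $i$ meets no opposite label. During an attempt it travels at most
$\ell R$, so it meets only labels that visit $W$. There are at most $|W|+\ell$ of these.
\end{proof}

\section{Proof of Theorem \ref{th_coupling}}\label{sec_coupling}
\subsection{Comparison with a source process}
The source process $(\xi^n_t)$ starts from $\xi_0^n(x):={\bf 1}_{\{x>n\}}$. When it is
coupled with any process $(\eta_t)$, all positive discrepancies start in $[1,n]$ and all
negative ones start in $(n,\infty)$. Let
$\Delta_s:=\Gamma_s(\eta_0)-\Gamma_s(\xi_0^n)$. The next lemma reads off the local order
of the two processes from their currents.
\begin{lemma}\label{lem_source}
Fix $K$. The following statements hold with probability tending to $1$ as $t\to\infty$,
uniformly in $\eta_0\in\X$ and $n\le mt$.

(i) If $\Delta_s-\Delta_t>\sqrt t$ for some $s\le t$, then $\eta_t\le\xi^n_t$.

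(ii) If $\Delta_s-\Delta_t>\sqrt t+K$ for some $s\ge t$, then $\eta_t\ge\xi_t^n$ on
$[1,K]$.
\end{lemma}
\begin{proof}{Lemma}{lem_source}
Let $E$ be the event that no label starting in $[1,4Rt]$ meets more than $\sqrt t$
opposite labels, and no label starting beyond $4Rt$ is in $[1,K]$ at time $t$. A label
jumps at rate at most $2$, by at most $R$ sites. So Lemma \ref{lem_meet} and the
exponential Markov inequality give
\[
\Prob(E^c)\le4RtCe^{-c\lfloor\sqrt t\rfloor}+\sum_{y>4Rt}e^{2(e-1)t-(y-K)/R}\longrightarrow0 .
\]
We work on $E$. All positive labels start in $[1,4Rt]$, since $m\le R$.

(i) By \eqref{kills}, $A_t^->\sqrt t$. Suppose a positive label $i$ is alive at time $t$.
Each negative label killed before $t$ started to the right of $i$. Either it changed
order with $i$, or it was killed at a site of $[1,R]$ while $i$ was on its left. In both
cases it met $i$. So $i$ met more than $\sqrt t$ negative labels, which is excluded.

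(ii) By \eqref{kills}, more than $\sqrt t+K$ positive labels are alive at time $t$.
Suppose a negative label is in $[1,K]$ at time $t$. More than $\sqrt t$ positive labels
are then on its right. It has changed order with each of them, which is excluded.
\end{proof}

\begin{proposition}\label{prop_order}
Let $0\le\rho<\rho'\le\rho_c$. If $\eta_0$ satisfies $(C_\rho)$ and $\eta_0'$ satisfies
$(C_{\rho'})$, then $\Prob(\eta_t\le\eta_t'\mbox{ on }[1,K])\to1$ for every $K$.
\end{proposition}
\begin{proof}{Proposition}{prop_order}
Choose $u\in(\rho,\rho')$, and set $v:=f'(u)\in(0,m)$ and $n:=\lfloor vt\rfloor$. Since
$G$ is nonincreasing and $1$-Lipschitz in its second variable,
$\Phi_s(\xi^n_0)=G(s,n)$. By Proposition \ref{prop_current} and Lemma
\ref{lem_legendre}, for each fixed $s>0$,
\[
t^{-1}\big[\Gamma_{st}(\eta_0)-\Gamma_{st}(\xi_0^n)\big]\longrightarrow d(s):=sf(\rho)-G(s,v)
\]
in probability. For $s$ near $1$ we have $G(s,v)=(ms-v)^2/(4ms)$, whose derivative at
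$s=1$ is $f(u)$. So $d'(1)=f(\rho)-f(u)<0$, and $d(s)>d(1)$ for some $s<1$. By Lemma
\ref{lem_source}(i), $\eta_t\le\xi_t^n$ with probability tending to $1$.

For $\eta_0'$, the corresponding derivative is $f(\rho')-f(u)>0$, and the corresponding
inequality holds for some $s>1$. By Lemma \ref{lem_source}(ii), $\xi^n_t\le\eta_t'$ on
$[1,K]$ with probability tending to $1$.
\end{proof}

\subsection{Invariant measures with prescribed current}
\begin{lemma}\label{lem_stat}
If $\mu$ is invariant, then $\mu$-almost every $\eta$ satisfies $(C_{\varrho(\eta)})$,
and $\int j\,d\mu=\int f(\varrho)\,d\mu$.
\end{lemma}
\begin{proof}{Lemma}{lem_stat}
For the stationary process, $\Gamma$ has stationary integrable increments. By the
ergodic theorem, $\Gamma_t/t$ converges almost surely and in $L^1$ to a limit with mean
$\int j\,d\mu$. For $\mu$-almost every $\eta$, Proposition \ref{prop_current} then shows
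that the deterministic quantity $\Phi_t(\eta)/t$ converges, to the same limit. This limit
lies in $[0,J_c]$, so it equals $f(\rho)$ for some $\rho\in[0,\rho_c]$. By Lemma
\ref{lem_legendre}, $\eta$ satisfies $(C_\rho)$, and hence $\rho=\varrho(\eta)$.
\end{proof}

\begin{lemma}\label{lem_exist}
For each $\rho\in[0,\rho_c]$ there is an invariant measure $\mu_\rho$ under which
$\varrho=\rho$ almost surely, and we may take $\mu_{\rho_c}=\mu_c$. This measure
satisfies $(C_\rho)$ and $\int j\,d\mu_\rho=f(\rho)$.
\end{lemma}
\begin{proof}{Lemma}{lem_exist}
The last sentence follows from the first and Lemma \ref{lem_stat}. That lemma also gives
$\int f(\varrho)\,d\mu_c=f(\rho_c)$, so $\varrho=\rho_c$ almost surely under $\mu_c$.

Let $\rho<\rho_c$. Let $(\zeta_t)$ be the stationary process on $\Z$ with law $\nu_\rho$,
and let $\eta_0$ be the restriction of $\zeta_0$ to $\N^*$. Define a third process
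$(\omega_t)$ on $(R,\infty)$, started from the restriction of $\zeta_0$, by treating the
sites $y\le R$ as a sink. That is, a mark $(x,y)$ with $y\le R<x$ empties $x$, and marks
starting from a site $y\le R$ are ignored. Then
\[
\omega_t\le\min(\eta_t,\zeta_t)\quad\mbox{on }(R,\infty).
\]
After a shift by $R$, $(\omega_t)$ is a half-line process with boundary rates $(0,b)$,
which satisfy \eqref{hyp_bd}. We mark the quantities attached to it by a superscript $0$.

By the proof of Lemma \ref{lem_prop}, $\omega_t$ and $\zeta_t$ differ at finitely many
sites of $(R,\infty)$. By conservation of particles, $\Gamma_t^0$ exceeds the net
leftward current of $\zeta$ across $R+1/2$ by $\sum_{x>R}[\zeta_t(x)-\omega_t(x)]\ge0$.
Hence $\Exp\Gamma^0_t\ge tf(\rho)$.

Choose a sequence of times along which the time-averaged laws of $\omega$ and $\eta$
converge, to $\mu^0$ and $\mu$ respectively. Each limit is invariant for its own process.
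By \eqref{mean_current} and Lemma \ref{lem_stat},
\[
\int f(\varrho^0)\,d\mu^0=\int j^0\,d\mu^0\ge f(\rho).
\]
Since $\mu^0\le\nu_\rho$, we have $\varrho^0\le\rho$ almost surely. As $f$ is strictly
increasing on $[0,1/2]$, it follows that $\varrho^0=\rho$ almost surely. In particular,
the lower density is $\mu^0$-almost surely at least $\rho$.

Since $\mu$ dominates $\mu^0$ on $(R,\infty)$, we get $\varrho\ge\rho$ almost surely
under $\mu$. On the other hand, $\eta_0$ satisfies $(C_\rho)$. So Lemma \ref{lem_stat},
\eqref{mean_current} and Lemma \ref{lem_legendre} give
$\int f(\varrho)\,d\mu=\int j\,d\mu=f(\rho)$. Hence $\varrho=\rho$ almost surely, and we
take $\mu_\rho:=\mu$.
\end{proof}

\subsection{Conclusion}
Let $\eta_0,\eta_0'$ satisfy $(C_\rho)$. Fix $K\ge R$ and $\delta>0$, and put
$\rho^-:=\max(\rho-\delta,0)$ and $\rho^+:=\min(\rho+\delta,\rho_c)$. Let $\xi_0^-$ have
law $\mu_{\rho^-}$ if $\rho>0$, and let $\xi_0^-:={\bf 0}$ if $\rho=0$. Let $\xi_0^+$
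have law $\mu_{\rho^+}$ if $\rho<\rho_c$, and let $\xi_0^+:={\bf 1}$ if $\rho=\rho_c$.
By Proposition \ref{prop_order} or by attractiveness,
\begin{equation}\label{sandwich}
\lim_{t\to\infty}\Prob\big(\xi_t^-\le\eta_t\le\xi_t^+\mbox{ and }
\xi_t^-\le\eta_t'\le\xi_t^+\mbox{ on }[1,K]\big)=1 .
\end{equation}

In all cases $\Exp j(\xi^\pm_t)\to f(\rho^\pm)$. This is clear for the stationary
processes. For those started from ${\bf 0}$ or ${\bf 1}$, the expectation is monotone in
$t$, and its limit is identified by \eqref{mean_current} and Lemma \ref{lem_legendre}.
When $\xi^-\le\xi^+$ on $[1,R]$, we have
\[
\sum_x[\alpha(x)+\gamma(x)]\,|\xi^+(x)-\xi^-(x)|=j(\xi^+)-j(\xi^-).
\]
So Lemma \ref{lem_kill} and \eqref{sandwich} give
\begin{equation}\label{close}
\limsup_{t\to\infty}\Prob(\xi^-_t\ne\xi_t^+\mbox{ on }[1,K])\le C_K[f(\rho^+)-f(\rho^-)].
\end{equation}
The right side is at most $2mC_K\delta$. By \eqref{sandwich}, it also bounds
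$\limsup_t\Prob(\eta_t\ne\eta_t'\mbox{ on }[1,K])$. Letting $\delta\to0$ proves Theorem
\ref{th_coupling}.\hfill$\square$

\section{Proof of Theorem \ref{th_inv}}\label{sec_inv}
Lemma \ref{lem_exist} provides $\mu_\rho$ and its current. Applying Theorem
\ref{th_coupling} with $\eta_0'$ of law $\mu_\rho$, we obtain
\begin{equation}\label{sufficient}
\eta_0\mbox{ satisfies }(C_\rho)\quad\Longrightarrow\quad\eta_t\to\mu_\rho
\mbox{ in distribution.}
\end{equation}
In particular, no other invariant measure satisfies $(C_\rho)$.

For $\rho<\rho'$, apply Proposition \ref{prop_order} to stationary processes with laws
$\mu_\rho$ and $\mu_{\rho'}$. This gives $\mu_\rho\le\mu_{\rho'}$. The argument for
\eqref{close} applies to the same pair. It shows that the marginals of the two measures
on $[1,K]$ are within $C_K[f(\rho')-f(\rho)]$ in total variation. So the family is
continuous.

Let $\mu$ be invariant and $F$ continuous. By Lemma \ref{lem_stat}, \eqref{sufficient}
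and dominated convergence,
\[
\int F\,d\mu=\lim_{t\to\infty}\int\Exp[F(\eta_t)\mid\eta_0=\eta]\,\mu(d\eta)
=\int\Big(\int F\,d\mu_{\varrho(\eta)}\Big)\mu(d\eta).
\]
The measures $\mu_\rho$ are carried by the disjoint sets $\{\varrho=\rho\}$. So if $\mu$
is extremal, then $\varrho$ is almost surely constant and $\mu$ is one of the $\mu_\rho$.
Conversely, suppose $\mu_\rho$ is a proper convex combination of two invariant measures.
Both are carried by $\{\varrho=\rho\}$, so both equal $\mu_\rho$ by the last
display.\hfill$\square$

\section{Proof of Theorem \ref{th_conv}}\label{sec_conv}
By \eqref{sufficient}, (i) implies (ii), and clearly (ii) implies (iii). Assume (iii).
For $T>0$, let
\[
g_T(\eta):=\Exp\big|\Gamma_T(\eta)/T-f(\rho)\big| .
\]
This function is bounded, and it is continuous by the Harris construction. The $L^1$
distance between $\Gamma_t$ and $T^{-1}\int_0^t(\Gamma_{s+T}-\Gamma_s)\,ds$ is at most a
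constant times $T$. So the Markov property and (iii) give
\[
\limsup_{t\to\infty}\Exp\big|\Gamma_t(\eta_0)/t-f(\rho)\big|
\le\lim_{t\to\infty}\frac1t\int_0^t\Exp g_T(\eta_s)\,ds=\int g_T\,d\mu_\rho .
\]
Since $\mu_\rho$ satisfies $(C_\rho)$, Lemma \ref{lem_legendre} shows that the right side
tends to $0$ as $T\to\infty$. The converse direction of the same lemma now gives (i).

Finally, let $\eta_0$ be deterministic, and suppose the time-averaged law has a limit.
Then $\Exp\Gamma_t(\eta_0)/t$ converges by \eqref{mean_current}. By Proposition
\ref{prop_current}, so does $\Phi_t(\eta_0)/t$, and its limit is $f(\rho)$ for some
$\rho\in[0,\rho_c]$. By Lemma \ref{lem_legendre}, $\eta_0$ satisfies
$(C_\rho)$.\hfill$\square$

\section{The critical density}\label{sec_explicit}
\begin{proof}{Proposition}{prop_explicit}
Suppose that \eqref{product} holds with $\lambda\ge1/2$. Then $\nu_\lambda$ is invariant,
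and it satisfies $(C_{\rho_c})$ because $\rho_c\le1/2$. By Theorem \ref{th_inv},
$\nu_\lambda=\mu_c$. So $J_c=f(\lambda)$ and $\rho_c=1-\lambda$. This settles both cases
when $\lambda\ge1/2$.

Let $\lambda<1/2$. In case (a), replacing $\lambda$ by $1/2$ raises $\alpha$ and lowers
$\gamma$. In case (b), the function $w\mapsto\gamma(1)w-\alpha(1)(1-w)-f(w)$ is positive
on $(\lambda,1]$. Its value at $1/2$ shows that $\gamma(1)>\alpha(1)+m/2$, and we lower
$\gamma(1)$ to $\alpha(1)+m/2$. In both cases the new rates satisfy \eqref{product} with
density $1/2$, so their critical current is $m/4$. By \eqref{mono_rates}, the original
rates have $J_c\ge m/4$. Hence $\rho_c=1/2$.
\end{proof}

\end{document}
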